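\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand\calT{\mathcal T}
\newcommand\Tgn{\calT_{g,n}}
\newcommand\Tgnp{\calT_{g',n'}}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\calL{\mathcal L}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\fsp{\mathfrak{sp}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Infinitesimal isometric embeddings]{Infinitesimal isometric embeddings of Teichm\"uller spaces are covering constructions}
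\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benirschke and Serv\'an proved that distance-preserving maps between Teichm\"uller spaces of dimension at least $2$ come from branched coverings. We show that this rigidity is already present in a single tangent space, and even in a generic real $2$-plane inside it. Every real-linear isometric embedding of such a plane into a tangent space of a finite-dimensional Teichm\"uller space is, up to a unimodular scalar, the derivative of a covering construction. It follows that every length-preserving map defined on a connected open subset of Teichm\"uller space extends to a covering construction, and that a generic planar section of the unit ball determines the Riemann surface up to complex conjugation.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Tgn$ be the Teichm\"uller space of a closed surface $\Sigma$ of genus $g$ with a set $P$ of $n$ marked points, where $3g-3+n>0$. The Teichm\"uller metric is defined by a norm on each tangent space $T_X$. Royden \cite{Ro} and Earle--Kra \cite{EK} classified its isometries by proving a stronger, pointwise statement: for $2g+n\geq5$, a $\CC$-linear isometry between two tangent spaces of $\Tgn$ is induced, up to a scalar, by an isomorphism of Riemann surfaces. In this paper we prove a pointwise statement for isometric embeddings.

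The known embeddings arise as follows. Let $(\Sigma',P')$ be a surface of genus $g'$ with $n'$ marked points. Call a branched covering $h:\Sigma'\to\Sigma$ with ramification set $R(h)$ \emph{admissible} if
\[
h^{-1}(P)=P'\cup R(h).
\]
Pullback of conformal structures along such an $h$ is a distance-preserving map \cite[Appendix~A]{BS}
\[
f_h:\Tgn\to\Tgnp,
\]
called a \emph{covering construction}. We allow $h$ to reverse orientation, so $f_h$ is holomorphic or antiholomorphic. Benirschke and Serv\'an \cite[Theorem 1.1]{BS} proved that for $2g+n\geq5$ there are no other distance-preserving maps $\Tgn\to\Tgnp$.

Our main result recovers the covering from one tangent space, or from a small subspace of it. It involves a notion of \emph{generic vector} in $T_X$, given in Definition~\ref{def:generic}. On every $X$, the vector $\bar q/|q|$ is generic for almost every quadratic differential $q$.

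\begin{theorem}[\textbf{Linear isometric embeddings are geometric}]\label{thm:main}
Suppose $2g+n\geq5$, and let $X\in\Tgn$ and $Y\in\Tgnp$ be arbitrary. Let $V=T_X$ or, more generally, let $V\subseteq T_X$ be a real subspace that contains a generic vector and is not contained in a complex line. If $L:V\to T_Y$ is $\RR$-linear and norm-preserving, then there are a covering construction $f_h$ and a constant $c\in\CC$, $|c|=1$, such that
\[
f_h(X)=Y\qquad\text{and}\qquad L=c\cdot df_h|_V.
\]
\end{theorem}

In particular $V$ may have real dimension $2$. Neither hypothesis on $V$ can be dropped. A real or complex line embeds isometrically in every $T_Y$. If $X=f_{h_0}(X_0)$ for a covering construction from a smaller Teichm\"uller space, then $df_{h_0}(T_{X_0})$ embeds isometrically in $T_{X_0}$, although no covering construction goes in that direction.

\subsection{Length-preserving maps}
The case $V=T_X$ gives the following strengthening of the theorem of Benirschke and Serv\'an. The map need only be defined locally, and it is not assumed to preserve distances or geodesics, even locally.

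\begin{corollary}[\textbf{Length-preserving maps are geometric}]\label{cor:maps}
Suppose $2g+n\geq5$. Let $\mathcal U\subseteq\Tgn$ be open and connected, and let $f:\mathcal U\to\Tgnp$ be continuous. Assume that either
\begin{enumerate}
\item $f$ preserves the length of every path, or
\item at a dense set of points, $f$ is differentiable and its derivative is a positive multiple of a norm-preserving map.
\end{enumerate}
Then $f$ is the restriction of a covering construction.
\end{corollary}

Thus no open piece of a Teichm\"uller space can be bent or folded inside another one, whatever the codimension. By (2), there are no new conformal immersions either. The proof is at the end of Section~\ref{sec:geometric}.

\begin{corollary}[\textbf{Low complexity cases}]
Theorem~\ref{thm:main} and Corollary~\ref{cor:maps} hold for the domains $\calT_{1,2}$ and $\calT_{2,0}$, once these are identified with $\calT_{0,5}$ and $\calT_{0,6}$. Both fail for domains of complex dimension one.
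\end{corollary}
\begin{proof}
The hyperelliptic identifications are biholomorphic isometries. In dimension one, $T_X$ is a complex line, and folding the hyperbolic plane along a geodesic preserves lengths.
\end{proof}

\subsection{Planar sections of the unit ball}
Theorem~\ref{thm:main} also strengthens Royden's pointwise theorem, which uses the whole unit ball and its complex structure.

\begin{corollary}
Let $X,Y\in\Tgn$ with $2g+n\geq5$. Let $V\subseteq T_X$ be a real $2$-plane that contains a generic vector and is not a complex line. If $V$ is linearly isometric to a plane in $T_Y$, then $Y$ is isomorphic, as a Riemann surface with marked points, to $X$ or to its complex conjugate.
\end{corollary}
\begin{proof}
The covering given by Theorem~\ref{thm:main} has degree one, by \eqref{eq:degree}.
\end{proof}

\subsection*{Related work}
The proof in \cite{BS} uses Antonakoudis' theorem that isometric discs are holomorphic or antiholomorphic \cite{Ant}, and the algebraicity theorems of Wright \cite{Wr} and Filip \cite{Fi}. More recently Jia \cite{Jia} showed that totally geodesic complex submanifolds of dimension at least $3$ are images of covering constructions, and Apisa and Jia \cite{AJ} classified the higher-dimensional totally geodesic subvarieties. These results concern submanifolds that contain complete Teichm\"uller discs. No such submanifold is given in our setting, and we use no dynamics.

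Gekhtman and Greenfield \cite{GG}, building on Markovic \cite{Ma}, classified the $\CC$-linear isometric embeddings of \emph{cotangent} spaces. An embedding of tangent spaces is dual to a quotient map, to which their theorem does not apply. The idea of reducing to their theorem through an umkehr map is due to Benirschke and Serv\'an. Our main tool, Lemma~\ref{lem:AS}, is a form of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
It suffices to treat a plane $V$. The quadratic differentials $q$ with $\bar q/|q|\in V$ form a real surface. The umkehr map sends such a $q$ to the differential $\phi$ of the same area with $\bar\phi/|\phi|=L(\bar q/|q|)$. The equation $\|\phi\|=\|q\|$ is a relation between the periods of $\sqrt\phi$ and of $\sqrt q$, and it holds to second order along the graph of the umkehr map.

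In Section~\ref{sec:monodromy} we show that such a relation can be differentiated along the monodromy group, and that this group is large. In Section~\ref{sec:umkehr} we deduce that a piece of the umkehr map extends to a real-algebraic map on an open set of quadratic differentials. In Section~\ref{sec:linear} we prove that the extension is $\CC$-linear, possibly after conjugating $Y$. The theorem of Gekhtman and Greenfield then gives a branched covering, and in Section~\ref{sec:geometric} we show that it is admissible.

\section{Preliminaries}\label{sec:prelim}
Throughout, $2g+n\geq5$. The surfaces $X$ and $Y$ are compact, with marked sets $P$ and $P'$.

\subsection*{The Teichm\"uller norm}
The line bundle $\calL=K_X^2(P)$ has degree $4g-4+n\geq2g+1$, so it is very ample. The space $Q(X)=H^0(X,\calL)$ carries the norm $\|q\|=\int_X|q|$, and $T_X$ is its dual. For $q\neq0$ and any integrable quadratic differential $v$, put $\mu_q(v)=\int_Xv\,\bar q/|q|$. For meromorphic $v$ we have
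\begin{equation}\label{eq:strict}
\re\mu_q(v)\leq\|v\|,\quad\text{with equality only if }v\in\RR_{\geq0}\,q.
\end{equation}
The norm on $Q(X)$ is $C^1$ away from $0$, with derivative $\re\mu_q$ at $q$, and $q\mapsto\|q\|\mu_q$ is a homeomorphism $Q(X)\to T_X$; see \cite{Ro} and \cite[\S9.3]{Ga}. The same facts hold for $Y$.

\subsection*{Double covers}
For $0\neq\phi\in Q(Y)$, let $\hat Y\to Y$ be the smooth, possibly disconnected, double cover on which $\phi$ is the square of a holomorphic $1$-form $\eta$. Its branch points are the points where $\phi$ has odd order. Let $H=H^1(\hat Y,\QQ)^-$ be the anti-invariant cohomology. We identify $H^{1,0}$ with the space of anti-invariant holomorphic forms and put
\[
(\alpha,\beta)=\frac i4\int_{\hat Y}\alpha\wedge\beta,\qquad \|\alpha\|^2=(\alpha,\bar\alpha)\quad\text{for }\alpha\in H^{1,0}.
\]
The product of $\alpha,\beta\in H^{1,0}$ is a meromorphic quadratic differential on $Y$ with $\|\alpha\beta\|\leq\|\alpha\|\|\beta\|$. Since $\eta$ vanishes at least twice over an unmarked branch point, $\eta H^{1,0}\subseteq Q(Y)$. Moreover
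\begin{equation}\label{eq:periods}
\|\phi\|=(\eta,\bar\eta),\qquad\mu_\phi(\eta\alpha)=(\alpha,\bar\eta).
\end{equation}
The second formula also holds for meromorphic $\alpha$ with $\eta\alpha$ integrable. If $\alpha$ has only simple poles, lying in a finite set $\mathbf y$, then $(\alpha,\bar\eta)$ is the topological pairing of $[\alpha]\in H^1(\hat Y\setminus\mathbf y)$ with $[\bar\eta]\in H^1(\hat Y,\mathbf y)$. This follows from Stokes' theorem, applied to the local primitives of $\bar\eta$ that vanish on $\mathbf y$.

A family of differentials over a smooth variety is \emph{equisingular} if its zeros and the marked points do not collide and keep their orders. Then the covers $\hat Y$ form a smooth family, $H$ is a polarized variation of Hodge structure, and $\|\phi\|$ is real-analytic. We always differentiate forms with the point of $Y$ held fixed. The derivative of a family of holomorphic forms represents the Gauss--Manin derivative. It has at most double poles, and these lie over moving, hence unmarked, branch points. \emph{The derivative of $\eta$ itself is holomorphic}: at a moving zero of $\phi$ of order $k\geq1$ it has the order of $y^{k/2-1}dy$.

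For $q\in Q(X)$ we write $\hat X,\omega,E$ in place of $\hat Y,\eta,H$. Let $Q^\circ\subseteq Q(X)$ be the set of sections of $\calL$ whose zeros are simple and unmarked. For $q\in Q^\circ$ we have $E^{1,0}=\{v/\omega:v\in Q(X)\}$, and the derivative of $\omega$ in the direction $v$ is $v/2\omega$. By dominated convergence the Hessian of the norm at $q$ is $\int_X|q|(\im(v/q))^2$, so its kernel is $\RR q$.

The complement of $Q^\circ$ is a hypersurface, the \emph{discriminant}. As $\calL$ is very ample, exactly two branch points collide at a general point of it. Up to a unit, the local model is $(x^2-t)\,dx^2$ or $x^{-1}(x-t)\,dx^2$, with $t$ a transverse parameter. In both cases
\begin{equation}\label{eq:log}
\int_X|v|^2/|q|=O(\log(1/|t|)).
\end{equation}
The local monodromy is a nonzero power of the Dehn twist about the \emph{vanishing cycle} $\delta$, the preimage of a short arc joining the two branch points. There are more than two branch points, so $\delta$ is nonseparating.

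\subsection*{Complexification}
Let $\bar X$ be the conjugate surface. The map $q\mapsto(q,\bar q)$ identifies $Q(X)\otimes_\RR\CC$ with $Q(X)\oplus Q(\bar X)$. To $q'\in Q(\bar X)$ we attach $\omega'$ and $E'$ as above. At a real point, where $q'=\bar q$, we have $E'=E$ as rational vector spaces, with $E'^{1,0}=E^{0,1}$ and $\omega'=\bar\omega$. Near a real point we extend the identification $E'=E$ by parallel transport. The pairing $(\,,)$ always refers to the orientation of $\hat X$. For $Y$ we use the analogous notation $\phi',\hat Y',\eta',H'$.

\subsection*{Variations of Hodge structure}
The \emph{monodromy algebra} of a local system on a smooth irreducible variety is the complex Lie algebra of the Zariski closure of its monodromy group. It is unchanged by dominant base change. The \emph{Hodge group} of a polarizable weight one Hodge structure is the smallest $\QQ$-group containing the circle that defines the Hodge decomposition. Its complex Lie algebra, the \emph{Hodge algebra}, is reductive. It contains the operator $J$ equal to $1$ in type $(1,0)$ and to $-1$ in type $(0,1)$.

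We use the following facts about smooth projective families over a smooth irreducible variety.
\begin{itemize}
\item[(H1)] Gauss--Manin connections are algebraic, also for punctured and relative cohomology. Flat maps between Gauss--Manin bundles are algebraic \cite[II.5.9, II.7.9]{De70}.
\item[(H2)] In a local flat trivialization, the Hodge algebras of the fibers lie in a fixed \emph{generic Hodge algebra}. The locus where they are smaller is a countable union of proper analytic subsets. The monodromy algebra is an ideal of the generic Hodge algebra \cite[Lemma 4, Theorem 1]{And}.
\item[(H3)] The monodromy invariant classes form a constant Hodge substructure. They are the restrictions of classes on any smooth compactification of the total space \cite[4.1.1, 4.1.2]{De71}.
\end{itemize}

\section{Monodromy and transcendence of periods}\label{sec:monodromy}
We first show that $E$ has large monodromy, although $X$ is fixed. Results of this kind are known; see \cite{Ka} and, for $n=0$, \cite{Ba}. We include a proof that covers all our cases.

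\begin{proposition}\label{prop:big}
The monodromy algebra of $E$ over $Q^\circ$ is $\fsp(E_\CC)$.
\end{proposition}
\begin{proof}
The group $\pi_1(Q^\circ)$ is generated by meridians of the discriminant. So the monodromy group is generated by transvections along vanishing cycles $\delta$, and the maps $n_\delta=(\cdot,\delta)\delta$ lie in the monodromy algebra. The loop $e^{it}q$ acts by $-1$. Hence there are no invariant vectors, and the vanishing cycles span $E$.

Group the vanishing cycles by the equivalence relation generated by $(\delta,\delta')\neq0$. The classes span the summands of an orthogonal decomposition $E=E_1\oplus\dots\oplus E_r$. A nonzero subspace of $E_i\otimes\CC$ that is stable under the $n_\delta$ contains a vanishing cycle, and then its whole class. Thus the $E_i$ are absolutely irreducible. They are pairwise non-isomorphic, since each $n_\delta$ acts on only one of them. An irreducible subalgebra of $\fsp$ generated by maps of the form $n_\delta$ is all of $\fsp$ \cite[Lemme 5.11]{De74}. So it suffices to prove $r=1$.

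The flat endomorphisms of $E$ form the algebra $\QQ^r$. By (H3) the Hodge circle acts on $\RR^r$ by algebra automorphisms, hence trivially. So the projection $\pi$ onto $E_1$ preserves $E^{1,0}$. The holomorphic map $T:Q^\circ\to Q(X)$, $Tq=\omega\cdot\pi\omega$, satisfies $\|Tq\|\leq\|q\|$. By the theorems of Riemann and Liouville it extends to a linear map. Furthermore
\[
\int_X|Tq|^2/|q|=\|\pi\omega\|^2\leq\|q\|
\]
on $Q^\circ$, so by Fatou's lemma the integral is finite for every $q\neq0$. Therefore $Tq$, as a section of $\calL$, vanishes at each double zero and at each marked zero of $q$.

This says that the vector field on $\mathbb P(Q(X)^*)$ defined by $T^*$ is tangent to the embedded curve $X$ and vanishes on $P$. As $2g-2+n>0$, it vanishes on $X$. The curve is irreducible and spans the projective space, so $T$ is a scalar $c$. Differentiating $\pi\omega=c\,\omega$ gives $\pi=c$ on $E^{1,0}$. Hence $r=1$.
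\end{proof}

\begin{lemma}\label{lem:torelli}
If $q\in Q^\circ$ and $v\in Q(X)\setminus\CC q$, then the derivative of $E^{1,0}$ at $q$ in the direction $v$ is nonzero.
\end{lemma}
\begin{proof}
The derivative of $v_1/\omega$ is $-vv_1/2\omega^3$. By the residue formula, its cup product with $v_2/\omega$ is $\sum_xc_x\,v(x)v_1(x)v_2(x)$, where $x$ runs over the zeros of $q$ and each $c_x$ is nonzero. Suppose this vanishes for all $v_1,v_2$. Write the divisor of $q$ as $D+D'$, where $D\neq0$ consists of the zeros at which $v\neq0$. The image of $Q(X)\to\calL|_D$ is isotropic for a nondegenerate form, so its codimension is at least $\frac12\deg D>0$. This codimension equals $h^1(\calL(-D))=h^0(K_X(-D'))$, which is at most $g-\frac12\deg D'$ by Clifford's theorem. Hence $\deg\calL\leq2g$, a contradiction.
\end{proof}

\begin{definition}\label{def:generic}
A differential $q\in Q^\circ$ is \emph{generic} if the Hodge group of $E\oplus E'$ at $(q,\bar q)$ is $\Sp(E)\times\Sp(E')$. A vector in $T_X$ is \emph{generic} if it is a positive multiple of $\mu_q$ for a generic $q$.
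\end{definition}

By Proposition~\ref{prop:big} and (H2), the pairs $(q,q')$ with smaller Hodge group form locally a countable union of proper complex analytic subsets. None of these contains an open set of real points. So the non-generic $q\in Q^\circ$ form locally a countable union of proper real-analytic subsets, and almost every $q$ is generic. Also, if a connected real-analytic submanifold of $Q^\circ$ contains a generic point $q_0$, then generic points are dense in it near $q_0$.

We now turn to transcendence. Let $Z$ be a smooth irreducible affine variety carrying an algebraic vector bundle with a flat algebraic connection. Let $\fg$ be the monodromy algebra. Let $S\subseteq Z$ be a Zariski dense, connected, real-analytic submanifold, contained in a simply connected open set $\Omega$. If $W$ is the space of flat sections over $\Omega$, then an algebraic section $\sigma$ is a holomorphic map $\Omega\to W$. A \emph{period function} is an expression $F=p(\sigma_1,\dots,\sigma_k)$, where $p$ is a polynomial on $W^k$ whose coefficients are regular functions on $Z$. For an endomorphism $\xi$ of $W$ put
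\[
\xi F=\frac{d}{dt}\Big|_{t=0}\,p(e^{t\xi}\sigma_1,\dots,e^{t\xi}\sigma_k).
\]
The next lemma and its proof are adapted from \cite[Theorem A]{BCFN}.

\begin{lemma}\label{lem:AS}
For every $s$ in a dense open subset of $S$ and every $\xi\in[\fg,\fg]$, there is $v_\xi\in T_sZ$ such that
\[
\xi F(s)=dF_s(v_\xi)
\]
for all period functions $F$ that vanish on $S$.
\end{lemma}
\begin{proof}
We may assume that the bundle has an algebraic frame. Let $\Pi:\Omega\to\GL_r(\CC)$ express this frame in a basis of $W$. Then $d\Pi=\Pi\Theta$ for a matrix $\Theta$ of algebraic $1$-forms. Let $\tilde S\subseteq Z\times\GL_r(\CC)$ be the graph of $\Pi|_S$, and let $\mathcal Z$ be its Zariski closure. Then $\mathcal Z$ is irreducible, and every nonempty open subset of $\tilde S$ is Zariski dense in it. With $G$ denoting the matrix coordinate, consider the algebraic $1$-form
\[
\vartheta=(dG-G\Theta)G^{-1}=d\Phi\cdot\Phi^{-1},\qquad\text{where }\Phi=G\Pi^{-1}.
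\]
Let $\mathcal Z^\circ$ be the Zariski open set on which $\mathcal Z$ is smooth and $\vartheta|_{T\mathcal Z}$ has maximal rank.

Near a point of $\tilde S\cap\mathcal Z^\circ$, the map $\Phi|_{\mathcal Z}$ has constant rank. It is therefore a submersion onto a germ of submanifold through the identity matrix. Let $\fh$ be the tangent space of this germ at the identity. Since $\Phi=1$ on $\tilde S$, we have $\vartheta(T_z\mathcal Z)=\fh$ for all $z$ in an open subset of $\tilde S$. By Zariski density this holds for all $z\in\mathcal Z^\circ$. The equation $d\vartheta=\vartheta\wedge\vartheta$ now shows that $\fh$ is a Lie algebra.

Consequently the continuation of $\Phi$ along paths in $\mathcal Z^\circ$ stays in the connected Lie group with Lie algebra $\fh$. This group thus contains the monodromy of every loop in $\mathcal Z^\circ$. As $\mathcal Z^\circ\to Z$ is dominant, $\fg$ lies in the smallest algebraic Lie algebra containing $\fh$. That algebra has the same derived algebra as $\fh$ \cite[Corollary 7.9]{Bo}. Hence $[\fg,\fg]\subseteq\fh$.

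At a point $(s,\Pi(s))\in\mathcal Z^\circ$, choose a tangent vector $(v_\xi,\dot G)$ to $\mathcal Z$ on which $\vartheta$ equals $-\xi$. This means $\dot G=d\Pi(v_\xi)-\xi\Pi$. A period function vanishing on $S$ defines a regular function on $Z\times\GL_r(\CC)$ that vanishes on $\mathcal Z$. Its derivative along $(v_\xi,\dot G)$ is $dF(v_\xi)-\xi F$, which must be zero.
\end{proof}

\section{The umkehr map of a plane}\label{sec:umkehr}
Until further notice, $V\subseteq T_X$ is a real $2$-plane that contains a generic vector and is not a complex line, and $L:V\to T_Y$ is $\RR$-linear and norm-preserving. Put $QV=\{q\neq0:\mu_q\in V\}$.

\begin{definition}
The \emph{umkehr map} $L_!:QV\to Q(Y)$ is given by $\|L_!q\|=\|q\|$ and $\mu_{L_!q}=L\mu_q$.
\end{definition}

\begin{lemma}\label{lem:char}
For $q\in QV$, we have $\phi=L_!q$ if and only if $\|\phi\|=\|q\|$ and
\begin{equation}\label{eq:linear}
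\re L\mu(\phi)=\re\mu(q)\quad\text{for all }\mu\in V.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi=L_!q$. By Hahn--Banach there is $\tilde q\in Q(X)$ with $\|\tilde q\|\leq\|q\|$ and $\re L\mu(\phi)=\re\mu(\tilde q)$ on $V$. Taking $\mu=\mu_q$ and using \eqref{eq:strict} gives $\tilde q=q$. Conversely, the two conditions give $\re L\mu_q(\phi)=\|\phi\|$, so $\phi=L_!q$ by \eqref{eq:strict}.
\end{proof}

Let $V^\perp=\{\chi\in Q(X):\re\mu(\chi)=0\text{ for all }\mu\in V\}$. The set $QV$ is cut out by the functions
\[
F_\chi(q)=\re\mu_q(\chi),\qquad\chi\in V^\perp.
\]
At $q\in QV\cap Q^\circ$ the map $\chi\mapsto dF_\chi$ is injective on $V^\perp$, because the Hessian of the norm has kernel $\RR q$ and $q\notin V^\perp$. So $QV\cap Q^\circ$ is a real-analytic surface, cut out transversally. Choose a disc in it in which generic points are dense.

Partition $Q(Y)\setminus\{0\}$ into finitely many smooth equisingular subvarieties. By Lemma~\ref{lem:char}, the graph of $L_!$ over our disc is a finite union of locally closed real-analytic sets. It is thus a countable union of real-analytic submanifolds. By Sard's theorem it contains a connected real-analytic surface $S$ that projects diffeomorphically onto an open subset of the disc.

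Regard $S$ as a set of real points of
\[
Q(X)\oplus Q(\bar X)\oplus Q(Y)\oplus Q(\bar Y),\qquad\text{with coordinates }(q,q',\phi,\phi').
\]
Its Zariski closure is irreducible and invariant under complex conjugation. Let $Z$ be a smooth, affine, conjugation invariant, dense open subset of the closure, on which $q,\bar q'\in Q^\circ$ and $\phi,\phi'$ are equisingular. Replace $S$ by a small disc in $S\cap Z$, and let $U$ be a small connected neighborhood of $S$ in the real locus of $Z$. Then $T_sZ=T_sU\otimes\CC$ for $s\in U$. The linear equations \eqref{eq:linear} hold on $U$.

By \emph{shrinking} we mean making $S$ and $U$ smaller, and replacing $Z$ by an affine open subset or by a connected finite \'etale cover to which $S$ and $U$ are lifted. This changes neither monodromy algebras nor the Zariski density of $S$.

Let $\fg$ be the monodromy algebra of $E\oplus E'\oplus H\oplus H'$ on $Z$. The weight argument in the next proof goes back to Satake \cite{Sa}.

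\begin{lemma}\label{lem:split}
The algebra $\fg$ has ideals $\fk_1\cong\fsp(E_\CC)$ and $\fk_2\cong\fsp(E'_\CC)$, which act trivially on $E'$ and on $E$ respectively. After shrinking, there are flat real embeddings
\[
A_i:E\to H,\quad B_j:E'\to H,\qquad A_i:E'\to H',\quad B_j:E\to H',
\]
which preserve Hodge types and commute with $\fg$. Maps with the same name agree over $U$. There is an orthogonal decomposition of rational variations $H=M\oplus H_0$, where $\fk_1\oplus\fk_2$ kills $H_0$, where $M$ is a sum of copies of $E$ and $E'$, and where
\[
M_\RR=\bigoplus_iA_i(E_\RR)\oplus\bigoplus_jB_j(E'_\RR)
\]
orthogonally. Over $U$ we have $(A_i\alpha,A_i\beta)=(\alpha,\beta)$ and $(B_j\alpha,B_j\beta)=-(\alpha,\beta)$. The variation $H'$ decomposes in the same way.
\end{lemma}
\begin{proof}
Complex conjugation on $Z$ fixes $S$. It exchanges the local systems $E$ and $E'$, and also $H$ and $H'$. So $\fg$ is invariant under this exchange.

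Since $S$ contains generic points, (H2) shows that the image of $\fg$ in $\fsp(E_\CC)\oplus\fsp(E'_\CC)$ is an ideal. By symmetry it is zero or everything. If it were zero, the Hodge structure $E$ would be locally constant by (H3). By Lemma~\ref{lem:torelli} the line $\CC q$ would be constant on $S$, and $V$ would be a complex line. So the image is everything.

The generic Hodge algebra is reductive, so it splits over $\QQ$ as $\fm=\fk_1\oplus\fk_2\oplus\fm_0$. Here $\fm_0$ is the kernel of the action on $E\oplus E'$, and $\fk_1,\fk_2\subseteq\fg$ are as stated. At any point of $Z$, write $J=J_1+J_2+J_0$ accordingly. Then $J_1$ and $J_2$ are the grading operators of $E$ and $E'$.

Let $W_1\otimes W_2\otimes W_0$ be an irreducible $\fm$-summand of $H_\CC$. For $l=1,2$, the extreme eigenvalues of $J_l$ on $W_l$ are $\pm m_l$, where $m_l$ is the sum of the entries of the highest weight. The only eigenvalues of $J$ are $\pm1$. Hence $m_1+m_2\leq1$, and in the case of equality $J_0$ vanishes on $W_0$. Therefore
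\[
H=(E\otimes\mathcal A)\oplus(E'\otimes\mathcal B)\oplus H_0,\qquad\mathcal A=\Hom_{\fk_1}(E,H),\quad\mathcal B=\Hom_{\fk_2}(E',H),
\]
and the rational local systems $\mathcal A,\mathcal B$ have type $(0,0)$ everywhere. The three summands are orthogonal, being isotypic for distinct self-dual representations.

The polarizations induce definite forms on $\mathcal A$ and $\mathcal B$. Their monodromy preserves a lattice, so it is finite, and it is trivial after shrinking. Take orthonormal real bases $A_i$ and $B_j$. The sign for $B_j$ appears because the polarization of $E'$ is opposite to that of $E$. The statements about $H'$ follow by symmetry.
\end{proof}

The main result of this section is that $L_!$ extends algebraically from a piece of the surface $QV$ to an open subset of $Q(X)$.

\begin{proposition}[Algebraicity of $L_!$]\label{prop:alg}
After shrinking, the following hold.
\begin{enumerate}
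\item There are regular functions $a_i,a_i',b_j,b_j'$ on $Z$, with $a_i'=\bar a_i$ and $b_j'=\bar b_j$ on $U$, such that $\sum a_ia_i'+\sum b_jb_j'=1$ and
\[
\eta=\sum a_iA_i\omega+\sum b_jB_j\omega',\qquad\eta'=\sum a_i'A_i\omega'+\sum b_j'B_j\omega.
\]
\item The projection $Z\to Q(X)\oplus Q(\bar X)$ is \'etale, and $U$ is the graph of a norm-preserving real-analytic map $u$ defined on an open subset of $Q(X)$.
\item At every point of $U$, the map $V\to\CC$, $\mu\mapsto\mu(q)$, is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s=(q,\phi)\in S$ be a point at which Lemma~\ref{lem:AS} applies. Every endomorphism $x$ of $E^{1,0}$ at $s$ extends to an element of $\fsp(E_\CC)$. Let $\xi_x\in\fk_1\subseteq[\fg,\fg]$ be the corresponding element.

The period function $F=(\eta,\eta')-(\omega,\omega')$ equals $\|\phi\|-\|q\|$ on $U$, so it vanishes on $S$. Its derivative at $s$ along $(\dot q,\dot\phi)\in T_sU$ is $\re L\mu_q(\dot\phi)-\re\mu_q(\dot q)$, which is zero by \eqref{eq:linear}. Hence $dF_s=0$, and Lemma~\ref{lem:AS} gives $\xi_xF(s)=0$. Write
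\[
\eta=\sum A_i\alpha_i+\sum B_j\bar\beta_j+\eta_0,\qquad\alpha_i,\beta_j\in E^{1,0},\quad\eta_0\in H_0^{1,0}.
\]
Then $\xi_x\eta=\sum A_ix\alpha_i$ and $\xi_x\eta'=\sum B_jx\beta_j$. So the equation $\xi_xF(s)=0$ reads
\[
\sum(x\alpha_i,\bar\alpha_i)+\sum(x\beta_j,\bar\beta_j)=(x\omega,\bar\omega).
\]
Taking for $x$ the orthogonal projection onto $\omega^\perp$ shows that all $\alpha_i$ and $\beta_j$ are multiples of $\omega$. Taking the identity gives $\sum\|\alpha_i\|^2+\sum\|\beta_j\|^2=\|\omega\|^2=\|\eta\|^2$, so $\eta_0=0$. This proves the relations in (1) on a dense subset of $S$. The sections $A_i\omega,B_j\omega'$ are algebraic by (H1) and are everywhere independent, and the same is true in $H'$. So (1) follows by Zariski density.

For (2), extend $F_\chi$ to $\chi=(\chi_1,\chi_2)\in Q(X)\oplus Q(\bar X)$ as the period function
\[
F_\chi=\tfrac12(\chi_1/\omega,\omega')+\tfrac12(\omega,\chi_2/\omega').
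\]
It vanishes on $S$ if $\chi\in V^\perp\otimes\CC$. Let $I$ be the image of $T_sZ$ in $Q(X)\oplus Q(\bar X)$. Since $I$ contains the complexified tangent space of $QV$, a functional that vanishes on $I$ has the form $dF_\chi$ with $\chi\in V^\perp\otimes\CC$. By Lemma~\ref{lem:AS}, $\xi_xF_\chi(s)=0$ for all $x$. This means $\chi_1\otimes\bar q+q\otimes\chi_2=0$, so $\chi$ is a multiple of the real point $(iq,-i\bar q)$. Hence $I$ has codimension at most one, and codimension zero unless $iq\in V^\perp$.

If $iq\in V^\perp$ held on all of $S$, then $I$ would lie in $(iV^\perp)\otimes\CC$, which has codimension two. So after shrinking, $iq\notin V^\perp$ on $S$. Together with $\mu_q(q)>0$ this gives (3), which is an open condition. It also shows that $U\to Q(X)$ is a submersion at $s$. By (1) we have $\|\phi\|=\|q\|$ on all of $U$. By Lemma~\ref{lem:char}, the fiber of $U\to Q(X)$ through $s$ is therefore a single point. This proves (2).
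\end{proof}

From now on we identify $S$ and $U$ with their projections to $Q(X)$. The following consequence will be applied twice to relative periods.

\begin{corollary}\label{cor:unipotent}
Consider an algebraic flat bundle on $Z$ that has $E\oplus E'$ as a direct summand, and let $\tilde\fg$ be its monodromy algebra. Suppose that $\xi\in[\tilde\fg,\tilde\fg]$ kills $E\oplus E'$. If a period function $F$ vanishes on $S$, then so does $\xi F$.
\end{corollary}
\begin{proof}
For $\chi\in V^\perp$ we have $dF_\chi(v_\xi)=\xi F_\chi=0$. Since $Z$ is \'etale over $Q(X)\oplus Q(\bar X)$, this gives $v_\xi\in T_sS\otimes\CC$. Hence $\xi F(s)=dF(v_\xi)=0$ for a dense set of $s\in S$.
\end{proof}

\section{Linearity of the umkehr map}\label{sec:linear}
Composing $L$ with the conjugation $T_Y\to T_{\bar Y}$ exchanges $\phi$ and $\phi'$. We call this \emph{conjugating $Y$}. The goal of this section is the following.

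\begin{proposition}[Linearity of $L_!$]\label{prop:linear}
Possibly after conjugating $Y$, the map $u$ is the restriction of a $\CC$-linear isometric embedding $T:Q(X)\to Q(Y)$.
\end{proposition}

We first study $u$ under rotation of $q$. The flow $(q,q')\mapsto(e^{it}q,e^{-it}q')$, $t\in\CC$, lifts to a local flow on $Z$. Its orbits are algebraic curves, which we call \emph{rotation curves}.

\begin{lemma}\label{lem:branch}
The branch points of $\hat Y\to Y$ and of $\hat Y'\to\bar Y$ are constant along rotation curves.
\end{lemma}
\begin{proof}
The two cases are symmetric. We treat $\hat Y$, and may assume that it has branch points and so is connected. By continuity it suffices to treat the rotation curve through a very general point. At such a point the Hodge group of $E\oplus E'\oplus H^1(Y)$ contains $\Sp(E)\times\Sp(E')\times1$, by (H2).

Let $C$ be a connected finite \'etale cover of this curve on which $e^{it/2}$ is single-valued. The variations $E$, $E'$ and $M$ are constant on $C$. Let $\mathcal Y$ be a smooth projective compactification of the family of double covers over $C$. Choose it so that the involution and the degree two map to $Y\times\bar C$ extend, where $\bar C$ is the compactification of $C$. By (H3) and semisimplicity, the inclusion $M\subseteq H$ lifts to a morphism of Hodge structures $M\to H^1(\mathcal Y,\QQ)^-$, written $\alpha\mapsto\tilde\alpha$. We claim that
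\begin{equation}\label{eq:wedge}
\tilde\alpha\wedge\tilde\beta=0\quad\text{for all }\alpha,\beta\in M^{1,0}.
\end{equation}
Pushing forward $\tilde\alpha\cup\tilde\beta\cup\gamma$ to $\bar C$ defines a morphism of Hodge structures
\[
M\otimes M\otimes H^1(Y)\to H^1(\bar C)(-1).
\]
The target has no part of type $(0,3)$, so the kernel contains $M^{0,1}\otimes M^{0,1}\otimes H^{0,1}(Y)$. The kernel is a Hodge substructure, so it is invariant under $\Sp(E_\CC)\times\Sp(E'_\CC)\times1$. Some element of this group sends $M^{0,1}$ to $M^{1,0}$. Thus the kernel contains $M^{1,0}\otimes M^{1,0}\otimes H^{0,1}(Y)$. Now $\tilde\alpha\wedge\tilde\beta$ is an invariant holomorphic $2$-form, so it comes from $H^{2,0}(Y\times\bar C)=H^{1,0}(Y)\otimes H^{1,0}(\bar C)$. It pairs to zero with $H^{0,1}(Y)$, which proves \eqref{eq:wedge}.

Take a basis of $M^{1,0}$ and write its lifts as $\alpha_l+f_l\,dt$. Here $\alpha_l$ is a holomorphic form and $f_l$ is an anti-invariant meromorphic function on each fiber. The lifts are closed, so $\dot\alpha_l=d_Yf_l$, where the dot is the $t$-derivative and $d_Y$ is the differential along the fibers. By Proposition~\ref{prop:alg} we can write $\eta=\sum c_l(t)\alpha_l$. Then
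\[
\dot\eta=\sum\dot c_l\alpha_l+d_Y\sum c_lf_l.
\]
Since $\dot\eta$ is holomorphic, the anti-invariant function $\sum c_lf_l$ has no poles, and so it is zero. By \eqref{eq:wedge} we have $f_m\alpha_l=f_l\alpha_m$. Multiplying by $c_l$ and summing gives $f_m\eta=0$. Hence $f_m=0$ and $\dot\alpha_m=0$. So the quadratic differential $\alpha_m^2$ on $Y$ is independent of $t$. Its points of odd order are exactly the branch points.
\end{proof}

\begin{lemma}\label{lem:zeros}
All zeros of $\phi$ are constant along rotation curves.
\end{lemma}
\begin{proof}
Suppose not. After shrinking, the zeros of $\eta$ are given by disjoint sections over $Z$, and each of them is either fixed by the flow or has nowhere vanishing velocity. By Lemma~\ref{lem:branch}, $\hat Y$ is locally constant along the flow, so all $t$-derivatives $\eta^{(k)}$ are holomorphic forms. Let $k$ be the smallest order of a moving zero of $\eta$, and let $\mathbf y=\{y_j\}$ be the set of moving zeros of order $k$. Put
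\[
\psi=\dot\eta\,\eta^{(k)},\qquad\rho=\psi/\eta.
\]
Differentiating the inclusion $\eta H^{1,0}\subseteq Q(Y)$ along the flow shows that $\psi\in Q(Y)$.

The function $\dot\eta/\eta$ has simple poles at the moving zeros and no other poles. The form $\eta^{(k)}$ vanishes at zeros of order greater than $k$. So $\rho$ has poles only on $\mathbf y$, and they are simple. Near $y_j$ write $\eta=p_j(y,t)(y-y_j(t))^k\,dy$ with $p_j\neq0$. The residue of $\rho$ at $y_j$ is then
\begin{equation}\label{eq:residue}
r_j=(-1)^{k+1}\,k\cdot k!\;p_j(y_j,t)\,\dot y_j^{\,k+1}\neq0.
\end{equation}

After shrinking, let $\mathbf y'$ be the sections of zeros of $\eta'$ that agree with $\mathbf y$ over $U$. Put
\[
\tilde H=H^1(\hat Y\setminus\mathbf y)^-,\qquad\tilde H'=H^1(\hat Y',\mathbf y')^-.
\]
The local systems $\tilde H/H$ and $\ker(\tilde H'\to H')$ are trivial. Let $\tilde\fg$ be the monodromy algebra of $E\oplus E'\oplus\tilde H\oplus\tilde H'$. It surjects onto $\fg$. Choose a basis $\mu_1,\mu_2$ of $V$ and $\chi_1,\chi_2\in Q(X)$ with $\re\mu_l(\chi_m)=\delta_{lm}$. On $S$ we have $\mu_q=\sum F_{\chi_l}\mu_l$ and $\mu_\phi(\psi)=L\mu_q(\psi)$. By \eqref{eq:periods}, the period function
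\[
F=(\rho,\eta')-\sum_lF_{\chi_l}\cdot L\mu_l(\psi)
\]
vanishes on $S$.

Fix $s\in S$. Let $C$ be a connected finite \'etale cover of the rotation curve through $s$ over which all four families of double covers are trivial. Then each $y_j$ is an algebraic map from $C$ to the fixed surface $\hat Y_s$. A loop $\ell$ in $C$ acts trivially on $E,E',H,H'$. So its monodromy is $1+N$ with $N^2=0$, and $N\in\tilde\fg$. On $\tilde H$ it acts by pushing each puncture $y_j$ along the loop $y_j(\ell)$. Thus $N\rho$ is Poincar\'e dual to $\pm2\pi i\sum r_j\,y_j(\ell)$, where $\rho$ and $r_j$ are taken at $s$.

Let $\tilde J\in\tilde\fg$ lift the element $J_M=J_1+J_2\in\fk_1\oplus\fk_2$ at $s$, and put
\[
\xi=\tfrac12\bigl([\tilde J,N]+[\tilde J,[\tilde J,N]]\bigr)\in[\tilde\fg,\tilde\fg].
\]
This element kills $E\oplus E'$. On $\tilde H'$ it equals $\frac12N(J_M^2-J_M)$, which kills $\eta'$ because $J_M\eta'=\eta'$ in $H'$. On $\tilde H$ it equals $\frac12(J_M+J_M^2)N$, and $\frac12(J_M+J_M^2)$ is the projection of $H_\CC$ onto $M^{1,0}$. Since $\eta\in M^{1,0}$, Corollary~\ref{cor:unipotent} gives
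\[
0=\xi F(s)=(N\rho,\bar\eta),\qquad\text{that is,}\qquad\sum_jr_j\int_{y_j(\ell)}\bar\eta_s=0.
\]
So the holomorphic $1$-form $\sum\bar r_j\,y_j^*\eta_s$ on the compactification of $C$ has no periods, and it vanishes. On the other hand, with $t=0$ at $s$, we have
\[
y_j^*\eta_s=\bigl(p_j(y_j,0)\,\dot y_j^{\,k+1}\,t^k+O(t^{k+1})\bigr)\,dt.
\]
By \eqref{eq:residue}, the coefficient of $t^k$ in our form is a nonzero multiple of $\sum|r_j|^2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:b}
Possibly after conjugating $Y$, all $b_j$ vanish, and on $U$ we have
\begin{equation}\label{eq:adjoint}
L\mu(\phi)=\mu(q),\qquad L\mu\bigl(\eta\cdot A_i(v/\omega)\bigr)=\bar a_i\,\mu(v)\qquad\text{for all }\mu\in V,\ v\in Q(X).
\end{equation}
\end{lemma}
\begin{proof}
Fix $q\in U$, and let $\zeta$ lie on the unit circle near $1$. By Lemma~\ref{lem:zeros}, $u(\zeta q)=m(\zeta)\phi$ with $|m(\zeta)|=1$. By Proposition~\ref{prop:alg}(3), there is a unique $\RR$-linear map $\lambda:\CC\to\CC$ with
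\[
\re\bigl(m\,L\mu(\phi)\bigr)=\re\bigl(\lambda(m)\,\mu(q)\bigr)\quad\text{for all }m\in\CC,\ \mu\in V.
\]
Equation \eqref{eq:linear} gives $\lambda(m(\zeta))=\zeta$. So $\lambda$ is invertible, and its inverse fixes $1$ and maps an arc of the unit circle into the unit circle. Hence $\lambda$ is the identity or complex conjugation. By continuity it does not depend on $q$. After possibly conjugating $Y$, it is the identity. Then $u(\zeta q)=\zeta u(q)$ and $L\mu(\phi)=\mu(q)$.

For $q\in S$ and $\mu=\mu_q$ we have $L\mu=\mu_\phi$. So \eqref{eq:periods} and Proposition~\ref{prop:alg}(1) give
\begin{equation}\label{eq:two}
L\mu\bigl(\eta\cdot A_i(v/\omega)\bigr)=a_i'\,\mu(v),\qquad L\mu\bigl(\eta\cdot B_j(\bar v/\omega')\bigr)=b_j'\,\overline{\mu(v)}.
\end{equation}
For $q\in U$, the line $\{\mu\in V:\mu(q)\in\RR\}$ is spanned by $\nu(q)=\im\mu_1(q)\,\mu_2-\im\mu_2(q)\,\mu_1$, where $\mu_1,\mu_2$ is a basis of $V$. On $S$ this line contains $\mu_q$, so \eqref{eq:two} holds there with $\mu=\nu(q)$. As $\nu$ is $\RR$-linear in $q$, both sides are then restrictions of regular functions on $Z$. By Zariski density, \eqref{eq:two} holds for all $q\in U$ and all $\mu\in V$ with $\mu(q)\in\RR$.

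Now fix $q\in U$, and use $w=\mu(q)$ as a coordinate on $V$. For $w$ in a small sector about the positive axis, apply \eqref{eq:two} at $\zeta q$, where $\zeta=\bar w/|w|$. Passing from $q$ to $\zeta q$ multiplies $\omega$ and $\eta$ by $\zeta^{1/2}$. It therefore fixes $a_i$ and multiplies $b_j$ by $\zeta$. The first equation in \eqref{eq:two} is unchanged. So it holds at $q$ for all $\mu$ in the sector, and by linearity for all $\mu\in V$. The second equation becomes
\[
L\mu\bigl(\eta\cdot B_j(\bar v/\bar\omega)\bigr)=\bar b_j\,\overline{\mu(v)}\,\frac{w}{\bar w}.
\]
Since $V$ is not a complex line, we can choose $v$ such that $\mu(v)=c_1w+c_2\bar w$ with $c_2\neq0$. The right side is then $\bar b_j(\bar c_1w+\bar c_2w^2/\bar w)$, while the left side is $\RR$-linear in $w$. Hence $b_j=0$.
\end{proof}

\begin{lemma}\label{lem:a}
The functions $a_i$ are constant on $Z$.
\end{lemma}
\begin{proof}
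The derivative of $\eta$ is holomorphic, so it is determined by its class. Hence on $U$
\[
d\phi=2\eta\,d\eta=\sum a_i\,\eta\cdot A_i(dq/\omega)+2\sum da_i\;\eta\cdot A_i\omega.
\]
Apply $L\mu$ and use \eqref{eq:adjoint} and $\sum|a_i|^2=1$. This gives $\mu(dq)=\mu(dq)+2\mu(q)\sum\bar a_i\,da_i$, so
\begin{equation}\label{eq:horizontal}
\sum\bar a_i\,da_i=0,\qquad\text{and therefore}\qquad\sum d\bar a_i\wedge da_i=0.
\end{equation}
Fix $q\in S$ and $v\in Q(X)$. Let $\partial$ and $\bar\partial$ be the Wirtinger derivatives at $t=0$ along $q+tv$, and put
\[
\alpha=\sum\bar\partial a_i\,A_i\omega=\bar\partial\eta,\qquad\beta=\sum\partial a_i\,A_i\omega.
\]
By \eqref{eq:horizontal}, $\alpha$ is orthogonal to $\eta$ and $\|\alpha\|=\|\beta\|$.

The class of $A_i\omega$ depends holomorphically on $q$. So the form $\bar\partial(A_i\omega)$ is exact, say equal to $df_i$. The function $f_i$ has at most simple poles, all at zeros of $\eta$. By Stokes' theorem, $\mu_\phi(\eta\,df_i)=(df_i,\bar\eta)=0$. Now apply $\bar\partial$ to the identity $L\mu(\eta\cdot A_i\omega)=\bar a_i\mu(q)$, keeping $\mu$ fixed and equal to $\mu_q$. Since $L\mu_q=\mu_\phi$, we obtain $\mu_\phi(\alpha\cdot A_i\omega)=\overline{\partial a_i}\,\|q\|$. Multiplying by $\partial a_i$ and summing,
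\[
\mu_\phi(\alpha\beta)=\|\beta\|^2=\|\alpha\|\|\beta\|.
\]
So equality holds in both steps of $\re\mu_\phi(\alpha\beta)\leq\|\alpha\beta\|\leq\|\alpha\|\|\beta\|$. If $\alpha\neq0$, then $|\beta/\alpha|$ is constant, so $\beta$ is a constant multiple of $\alpha$. By \eqref{eq:strict}, $\alpha\beta$ is a multiple of $\eta^2$. Then $\alpha$ is a multiple of $\eta$, which contradicts orthogonality. Hence $\alpha=\beta=0$. So $da_i=0$ at all points of $S$. The $a_i$ are thus constant on $S$, and by Zariski density on $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemmas~\ref{lem:b} and~\ref{lem:a}, we have $\eta=A\omega$ on $Z$. Here $A=\sum a_iA_i$ is flat and maps $E^{1,0}$ isometrically into $H^{1,0}$. Define a regular map $T:Z\to\Hom_\CC(Q(X),Q(Y))$ by $Tv=\eta\cdot A(v/\omega)$. Then
\[
\|Tv\|^2\leq\|q\|\int_X|v|^2/|q|.
\]
The right side is locally bounded on $Q^\circ$ and invariant under scaling of $q$. By \eqref{eq:log} it grows at most logarithmically at general points of the discriminant.

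A matrix entry of $T$ is algebraic over the field of rational functions in $(q,q')$. By the bound, the coefficients of its minimal polynomial have no polar divisor, so they are polynomials. They are bounded on general lines through the origin, so they are constants. Hence $T$ is constant. Finally, $Tq=\eta^2=\phi$ and $\|Tq\|=\|A\omega\|^2=\|q\|$ on $Z$, and the image of $Z$ in $Q(X)$ is dense.
\end{proof}

\section{Linear isometric embeddings are geometric}\label{sec:geometric}
The branched covering is supplied by the following theorem.

\begin{theorem}[{\cite[Theorem 1.3]{GG}}]\label{thm:GG}
If $2g+n\geq5$, then every $\CC$-linear isometric embedding $Q(X)\to Q(Y)$ has the form $c\,h^*/\deg h$, where $h:Y\to X$ is a nonconstant holomorphic map and $|c|=1$.
\end{theorem}

This theorem does not say that $h$ is admissible. For example, $Y$ could be $X$ with an extra marked point. The next lemma rules this out in our situation.

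\begin{lemma}\label{lem:poles}
Let $\chi$ be a meromorphic quadratic differential on $X$ with at most simple poles. If $\mu_q(\chi)=0$ for all $q\in S$, then all poles of $\chi$ are marked.
\end{lemma}
\begin{proof}
Suppose that $\chi$ has unmarked poles $x_1,\dots,x_m$, with $m\geq1$. Let $Q^\bullet\subseteq Q^\circ$ be the set of $q$ that vanish at no $x_j$, and shrink so that $q,\bar q'\in Q^\bullet$ on $Z$. Let $\mathbf x\subseteq\hat X$ be the preimage of $\{x_j\}$. Put
\[
\tilde E=H^1(\hat X\setminus\mathbf x)^-\cong H_1(\hat X,\mathbf x)^-,
\]
and let $\tilde E'$ be the corresponding relative cohomology for $q'$. With $\rho=\chi/\omega$, the period function $F=(\rho,\omega')$ vanishes on $S$. Let $\tilde\fg_1$ be the monodromy algebra of $\tilde E$ over $Q^\bullet$. Since $Z$ dominates $Q^\bullet\times\overline{Q^\bullet}$, the monodromy algebra of $\tilde E\oplus\tilde E'$ on $Z$ contains $\tilde\fg_1\oplus0$. The monodromy on $\tilde E/E$ is finite, so $\tilde\fg_1$ maps $\tilde E_\CC$ into $E_\CC$.

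We construct $N\in\tilde\fg_1$ with $N|_E=0$ and $N\rho\neq0$. Take $q\in Q^\bullet$ near a general point of the hyperplane $q(x_1)=0$. Then $q$ has one zero $x$ near $x_1$. Let $e\in H_1(\hat X,\mathbf x)^-$ be the preimage of a short arc from $x_1$ to $x$. The monodromy $\tau$ around the hyperplane is supported in a disc around $e$ and exchanges the endpoints of $e$. Hence
\[
\tau\beta=\beta-2r(\beta)\,e,
\]
where $r(\beta)$ is the coefficient of $\partial e$ in $\partial\beta$. Up to a nonzero constant, $r(\beta)$ is the residue of $\beta$ over $x_1$.

The variety $\{(q,x)\in Q^\bullet\times X:q(x)=0\}$ is Zariski open in a vector bundle over $X$, so it is connected. We can therefore move $q$ within $Q^\bullet$ until $x$ is about to collide with another branch point. Let $\delta$ be the vanishing cycle of this collision. The transported arc $e$ meets $\delta$ once over $x$, and all other intersections come in pairs. So the intersection number $e\cdot\delta$ is odd. Transport $\delta$ back. The map $n_\delta(\beta)=(\beta\cdot\delta)\delta$ lies in $\tilde\fg_1$, and hence so does
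\[
N=\tau n_\delta\tau^{-1}-n_\delta:\quad\beta\mapsto-2r(\beta)(e\cdot\delta)\,\delta.
\]
This map kills $E$. After parallel transport to a point $s\in S$ we have $N\rho\neq0$, because $\rho$ has a nonzero residue over $x_1$.

By Proposition~\ref{prop:big} there is $\sigma\in\tilde\fg_1$ with $(\sigma N\rho,\bar\omega)\neq0$ at $s$. The element $\xi=[\sigma,N]=\sigma N$ kills $E\oplus E'$ and satisfies $\xi F(s)\neq0$. This contradicts Corollary~\ref{cor:unipotent}, applied to $E\oplus E'\oplus\tilde E\oplus\tilde E'$.
\end{proof}

\begin{proof}[Finishing the proof of Theorem~\ref{thm:main}]
First let $V$ be a plane. Conjugating $Y$ exchanges holomorphic and antiholomorphic covering constructions. So by Proposition~\ref{prop:linear} and Theorem~\ref{thm:GG} we may assume that $u=\bar c\,h^*/\deg h$, where $h:Y\to X$ is holomorphic, $h^*Q(X)\subseteq Q(Y)$ and $|c|=1$. Then
\begin{equation}\label{eq:pullback}
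L\mu_q=c\,\mu_{h^*q}\quad\text{for all }q\in S.
\end{equation}
Let $\psi\in Q(Y)$. Its trace $\tr_h\psi$ is integrable, so it has at most simple poles. By \eqref{eq:pullback} we have $\mu_q(\tr_h\psi)=\bar c\,L\mu_q(\psi)$ on $S$. Since $V\cap iV=0$, the functional $\mu\mapsto\bar c\,L\mu(\psi)$ extends $\CC$-linearly to $T_X$. So it is evaluation at some $\chi_0\in Q(X)$. Lemma~\ref{lem:poles}, applied to $\tr_h\psi-\chi_0$, gives $\tr_h\psi\in Q(X)$. By Proposition~\ref{prop:admissible}, $h$ is admissible.

Through the markings of $X$ and $Y$, the map $h$ defines a covering construction with $f_h(X)=Y$. Its derivative is pullback of Beltrami forms, so $df_h(\mu_q)=\mu_{h^*q}$. The vectors $\mu_q$ with $q\in S$ span $V$. Hence \eqref{eq:pullback} gives $L=c\,df_h|_V$.

Now let $V$ be arbitrary, and let $\mu_0\in V$ be generic. Each $\mu\in V\setminus\CC\mu_0$ spans with $\mu_0$ a plane to which the above applies. By Proposition~\ref{prop:finite}, only finitely many $f_h$ send $X$ to $Y$. For each of them, at most one $c$ satisfies $L\mu_0=c\,df_h(\mu_0)$. So $V$ is the union of the proper subspace $V\cap\CC\mu_0$ and of finitely many subspaces $\ker(L-c\,df_h|_V)$. One of the latter must equal $V$.
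\end{proof}

It remains to pass from tangent spaces to maps.

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
We first check that (1) implies (2). A length-preserving map is locally Lipschitz, hence differentiable almost everywhere. Fix a constant vector field $v$ in a chart. The map $f$ preserves the length of every segment parallel to $v$, so Fubini's theorem gives $\|df(v)\|=\|v\|$ almost everywhere. Using a countable dense set of $v$, we see that $df$ is norm-preserving almost everywhere.

Now assume (2), and let $B$ be a coordinate ball with compact closure in $\mathcal U$. By Proposition~\ref{prop:finite}, only finitely many covering constructions $f_1,\dots,f_r$ map some point of $\bar B$ into $f(\bar B)$. By Theorem~\ref{thm:main},
\[
f(X)\in\{f_1(X),\dots,f_r(X)\}
\]
for a dense set of $X\in B$. By continuity this holds for all $X\in B$.

For $k\neq l$, the set $\{f_k=f_l\}$ has real codimension at least two. If both maps are holomorphic, or both are antiholomorphic, it is a proper complex analytic subset. Otherwise the kernel of $df_k-df_l$ at a point of the set contains no complex line. So this difference has rank at least $\dim_\CC\Tgn\geq2$, and the set lies locally in a submanifold of codimension two.

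The complement of these sets in $B$ is therefore connected and dense. It is the disjoint union of the relatively closed sets $\{f=f_k\}$. Hence $f=f_k$ on $B$ for one $k$. Covering constructions are real-analytic and $\mathcal U$ is connected, so the same one agrees with $f$ on all of $\mathcal U$.
\end{proof}

\appendix
\section{Covering constructions}
We prove the two facts about admissible coverings that were used above. The first is close to \cite[Appendix A]{BS}; Jia \cite{Jia} also recovers the marked points by Riemann--Roch.

\begin{proposition}\label{prop:admissible}
Let $h:Y\to X$ be nonconstant and holomorphic. If $h^*Q(X)\subseteq Q(Y)$ and $\tr_hQ(Y)\subseteq Q(X)$, then $h$ is admissible.
\end{proposition}
\begin{proof}
Let $e_y$ be the local degree of $h$ at $y$. Put $k_y=e_y$ if $y\in P'$, and $k_y=e_y-1$ otherwise. We must show that $k_y>0$ exactly when $h(y)\in P$. Some $q\in Q(X)$ has a pole at every point of $P$. Since $h^*q\in Q(Y)$, each $y\in h^{-1}(P)$ is marked or ramified. Thus $k_y\geq e_y/2$ at these points.

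Suppose that $k_{y_0}>0$ and $x=h(y_0)\notin P$. Let $D=\sum_{h(y)=x}k_y\,y$. By Riemann--Hurwitz,
\[
\deg K_Y(P'-D)=(2g-2)\deg h+\sum_{h(y)\neq x}k_y\geq\Bigl(2g-2+\frac n2\Bigr)\deg h>0.
\]
So $H^1(Y,K_Y^2(P'-D))=0$, and elements of $Q(Y)$ have arbitrary jets along $D$. Choose $\psi\in Q(Y)$ of order exactly $e_{y_0}-2$ at $y_0$, and of order at least $e_y-1$ at the other points $y$ over $x$. Under $x=y^e$, the trace of $y^{e-2}dy^2$ is $dx^2/(ex)$, and terms of higher order have holomorphic trace. So $\tr_h\psi$ has a pole at $x$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:finite}
For compact sets $K\subseteq\Tgn$ and $K'\subseteq\Tgnp$, only finitely many covering constructions satisfy $f_h(K)\cap K'\neq\emptyset$.
\end{proposition}
\begin{proof}
Counting the zeros of $h^*q$ for $q\in Q^\circ$ gives
\begin{equation}\label{eq:degree}
(4g-4+n)\deg h\leq4g'-4+n'.
\end{equation}
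The surface $\Sigma\setminus P$ has finitely many coverings of bounded degree, and for each of them there are finitely many choices of marked points over $P$. So the covering constructions form finitely many orbits under postcomposition with the extended mapping class group of $(\Sigma',P')$. This group acts properly discontinuously on $\Tgnp$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem{Ant} S. Antonakoudis, \emph{Isometric disks are holomorphic}, Invent. Math. 207 (2017).
\bibitem{AJ} P. Apisa and L. Jia, \emph{Contractive orbit closures and the classification of totally geodesic subvarieties of Teichm\"uller space}, arXiv:2612.29359.
\bibitem{Ba} D. Baraglia, \emph{Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations}, arXiv:1612.01583.
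\bibitem{BS} F. Benirschke and C. A. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. 452 (2024), 109817.
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem{De70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem{De71} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{De74} P. Deligne, \emph{La conjecture de Weil, I}, Publ. Math. IH\'ES 43 (1974).
\bibitem{EK} C. J. Earle and I. Kra, \emph{On isometries between Teichm\"uller spaces}, Duke Math. J. 41 (1974).
\bibitem{Fi} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
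\bibitem{Ga} F. P. Gardiner, \emph{Teichm\"uller theory and quadratic differentials}, Wiley, 1987.
\bibitem{GG} D. Gekhtman and M. Greenfield, \emph{Isometric submersions of Teichm\"uller spaces are forgetful}, Israel J. Math. 247 (2022).
\bibitem{Jia} L. Jia, \emph{Totally geodesic submanifolds of Teichm\"uller space in complex dimension at least three}, arXiv:2609.15602.
\bibitem{Ka} N. M. Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of Math. Studies 150, Princeton, 2002.
\bibitem{Ma} V. Markovic, \emph{Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. 120 (2003).
\bibitem{Ro} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, Princeton, 1971.
\bibitem{Sa} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).
\bibitem{Wr} A. Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space}, J. Differential Geom. 115 (2020).
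\end{thebibliography}

\end{document}
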